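\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[M\"obius-weighted ergodic averages without nilsequences]{Pointwise convergence of M\"obius-weighted ergodic averages without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ter\"av\"ainen proved that, for integer polynomials $P_1,\ldots,P_k$ and functions $f_i\in L^{q_i}$ with $\sum_i 1/q_i<1$, the ergodic averages
\[
\frac1N\sum_{n\leq N}\mu(n)f_1(T^{P_1(n)}x)\cdots f_k(T^{P_k(n)}x)
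\]
tend to $0$ almost everywhere, faster than any power of $1/\log N$. His proof depends on the quasipolynomial inverse theorem for the Gowers norms and on the equidistribution theory of nilsequences. We give a short proof that uses neither. Its deepest input is Davenport's exponential sum estimate of 1937. The main step is an elementary proof that $\|\mu\|_{U^{s+1}[N]}\ll_s\|\mu\|_{U^s[N]}^{c_s}\log N$ for every $s\geq2$. The argument also covers commuting transformations.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,\ldots,T_k$ be commuting invertible measure-preserving transformations of a probability space $(X,\nu)$, and let $P_1,\ldots,P_k\in\Z[y]$. For bounded functions $f_1,\ldots,f_k$, the averages
\begin{equation}\label{eq:unweighted}
\frac1N\sum_{n\leq N}f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x)
\end{equation}
converge in $L^2(X)$, by a theorem of Walsh~\cite{walsh}. The Furstenberg--Bergelson--Leibman conjecture predicts that they also converge almost everywhere; see~\cite{mirek} for a survey.

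Suppose now that the $n$th term of~\eqref{eq:unweighted} is multiplied by the M\"obius function $\mu(n)$. One then expects the averages to tend to $0$. For $k=1$, almost everywhere convergence was obtained in~\cite{EKLR} and~\cite{eisner}. Ter\"av\"ainen~\cite[Theorem 1.2]{ter} proved it for all $k$ when $T_1=\cdots=T_k$, with a rate of convergence. The purpose of this paper is to give a short and self-contained proof of his theorem, in the following form.

\begin{theorem}\label{thm:main}
Let $T_1,\ldots,T_k$ be commuting invertible measure-preserving transformations of a probability space $(X,\nu)$, and let $P_1,\ldots,P_k\in\Z[y]$. Suppose that $f_i\in L^{q_i}(X)$ for $1\leq i\leq k$, where $1<q_i\leq\infty$ and $\frac1{q_1}+\cdots+\frac1{q_k}<1$. Then, for every $A\geq0$ and almost every $x\in X$,
\[
\lim_{N\to\infty}\frac{(\log N)^A}{N}\sum_{n\leq N}\mu(n)f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x)=0.
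\]
\end{theorem}

We add two comments on the statement and its proof.
\begin{enumerate}
\item The case $T_1=\cdots=T_k$ is exactly~\cite[Theorem 1.2]{ter}, and the case $P_i(y)=y$ is~\cite[Theorem 1.3]{ter}. The common generalisation was anticipated in~\cite{ter} and takes no extra work here. We do not treat the separate result~\cite[Theorem 1.6]{ter} on other multiplicative weights.
\item From number theory we quote only Davenport's estimate, Chebyshev's bound for the number of primes, and two elementary divisor sums. These are stated in Subsection~\ref{sub:classical}.
\end{enumerate}

\subsection{Gowers norms of the M\"obius function}

Nearly all of the depth of Theorem~\ref{thm:main} lies in the estimate
\begin{equation}\label{eq:uniform}
\|\mu\|_{U^s[N]}\ll_{s,A}(\log N)^{-A}\qquad(s\in\N,\ A>0,\ N\geq3).
\end{equation}
In~\cite{ter} this is quoted from the work of Leng~\cite{leng}, combined with~\cite{TT}. Its proof there uses the quasipolynomial inverse theorem of Leng, Sah and Sawhney~\cite{LSS} and Leng's equidistribution theory for nilsequences. A second route in~\cite{ter} relies on Peluse's inverse theorem~\cite{peluse} instead, but it requires polynomials of distinct degrees and so excludes the pattern $n,2n$.

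As far as we know, all earlier proofs of even the qualitative bound $\|\mu\|_{U^s[N]}=o(1)$ for $s\geq3$ pass through an inverse theorem for the Gowers norms. For general $s$ that bound is due to Green, Tao and Ziegler~\cite{GT-mobius,GTZ}, and recent work on short intervals~\cite{MPPTW,ter-short} follows the same route. We replace this machinery with the following inequality.

\begin{theorem}\label{thm:lower}
For every integer $s\geq2$ there is $c_s>0$ such that, for all $N\geq3$,
\begin{equation}\label{eq:lower}
\|\mu\|_{U^{s+1}[N]}\ll_s\|\mu\|_{U^s[N]}^{c_s}\log N.
\end{equation}
Consequently,~\eqref{eq:uniform} holds.
\end{theorem}

Since the loss in~\eqref{eq:lower} is polynomial, a power saving for $\|\mu\|_{U^2[N]}$ would give a power saving for all the higher norms.

\subsection{Related work and sources of the ideas}

The passage from~\eqref{eq:uniform} to Theorem~\ref{thm:main} follows the plan of~\cite{ter}: a generalised von Neumann theorem, a truncation, and a lacunary subsequence argument. The lemmas of Sections~\ref{sec:GVNT} and~\ref{sec:main} are variants of known ones and are proved for completeness. In particular, Lemma~\ref{le:PET} is a form of an estimate of Frantzikinakis, Host and Kra~\cite{FHK}. It is proved by Bergelson's PET induction~\cite{bergelson}, with the shifts kept as formal variables as in~\cite{TZ}.

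What we believe to be new is Section~\ref{sec:mobius}, which draws on several earlier ideas. Dual functions come from~\cite{HK,GT-primes}. Bounding a $U^{s+1}$ norm by a $U^s$ norm is the degree lowering strategy of Peluse and Prendiville~\cite{PP,peluse}, and averaging over the coefficients of a linear pattern is used to a related end by Grimmelt and Ter\"av\"ainen~\cite{GrT}. The use of Cauchy--Schwarz to find additive relations among the frequencies of derivatives goes back to Gowers~\cite{gowers}. Our decomposition of $\mu$ is a variant of Vaughan's identity~\cite{vaughan}. It contains a weight of the Tur\'an--Kubilius kind that underlies K\'atai's criterion~\cite{katai}.

There are also two precedents for the shape of~\eqref{eq:lower}. Frantzikinakis and Host~\cite{FH} showed, qualitatively and by means of the inverse theorem, that $U^2$-uniform bounded multiplicative functions are uniform of all orders. Fan and Konieczny~\cite{FK} proved a polynomial inequality of this type for $q$-multiplicative sequences, which are defined in terms of digits.

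\section{Proof ideas}

Let $D$ be the dual function of order $s+1$ of $\mu1_{[N]}$, so that $\|\mu\|_{U^{s+1}[N]}^{2^{s+1}}$ is a constant multiple of $\E_{n\leq N}\mu(n)D(n)$. We estimate this correlation by Type I and Type II sums, working with $D$ itself in place of a nilsequence. Two observations make this possible.

The first is that only extremely unbalanced Type II sums are needed. Let $W$ be a parameter, which may be thought of as a large power of $\log N$, and let
\[
\rho(v)=\E_{W<p\leq2W}(1-p1_{p\mid v}),
\]
the average being over primes. This function equals $1$ for $v\leq W$, and $\mu*\rho$ is supported on $[1,2W]$. It can therefore play the role of the constant function $1$ in Vaughan's identity. Unlike the constant function, $\rho$ is Gowers uniform at all scales beyond a fixed power of $W$, and this disposes of the Type I sums. What remains are sums $\sum_{u,v}a(u)\mu(v)D(uv)$ with $W<u\leq W^{O(1)}$. In these we can afford to lose any fixed power of $u$ against the small quantity $\|\mu\|_{U^s[N]}$.

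The second observation is that $1/u$ is not a polynomial. If a Type II sum is large, then for many $h\in\Z^{s-1}$ there is a frequency $\alpha$ such that, for many $u$, the derivative $\Delta_{uh}\mu$ has substantial Fourier mass on the set where $u\xi\approx\alpha$. Repeated use of Cauchy--Schwarz forces some high order differences in $u$ of the frequencies ``$\xi=\alpha/u$'' to vanish. The corresponding differences of $1/u$ are nonzero, so $\alpha$ must be close to a rational with denominator $W^{O(1)}$. This leaves only $W^{O(1)}$ frequencies $\xi$, independent of $h$, and each of them is controlled by $\|\mu\|_{U^s[N]}$.

\section{Notation and preliminaries}

\subsection{Basic notation}

We write $Y\ll Z$ or $Y=O(Z)$ if $|Y|\leq CZ$ for a constant $C$, which may depend on any subscripts. We put $[N]=\{1,\ldots,N\}$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The symbol $\E$ denotes an average over a finite set. A function is \emph{$1$-bounded} if its modulus is at most $1$. The letter $p$ denotes a prime, $\tau$ is the divisor function, $*$ is Dirichlet convolution, and $\delta_m$ is the indicator function of $\{m\}$.

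\subsection{Gowers norms and dual functions}

For a function $f$ on an abelian group, put $\Delta_hf(x)=f(x)\overline{f(x+h)}$. For a tuple $h=(h_1,\ldots,h_s)$, put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$. If $s\geq1$ and $\theta\colon\Z\to\CC$ is supported on $[N]$, we define
\begin{equation}\label{eq:Us}
\|\theta\|_{U^s[N]}^{2^s}\coloneqq\frac1{N^{s+1}}\sum_{n\in\Z,\,h\in\Z^s}\Delta_h\theta(n)=\frac1{N^{s-1}}\sum_{h\in\Z^{s-1}}\bigl|\E_{n\in[N]}\Delta_h\theta(n)\bigr|^2.
\end{equation}
For general $\theta$, the norm is that of $\theta1_{[N]}$. This agrees with the normalisation in~\cite{ter} up to factors bounded in terms of $s$.

Let $G=\Z/2N\Z$. For $f\colon G\to\CC$ we put $\|f\|_{U^s(G)}^{2^s}\coloneqq\E_{x\in G,\,h\in G^s}\Delta_hf(x)$, which is nonnegative. For elements of $[N]$, the congruence $a+b\equiv c+d\pmod{2N}$ implies $a+b=c+d$. So if $f$ is $\theta1_{[N]}$ regarded as a function on $G$, then
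\begin{equation}\label{eq:cyclic}
\|\theta\|_{U^s[N]}^{2^s}=2^{s+1}\|f\|_{U^s(G)}^{2^s}.
\end{equation}
The Fourier transform is $\widehat f(\xi)=\E_{x\in G}f(x)e(-\xi x)$, where $\xi$ ranges over $\frac1{2N}\Z/\Z$. For $s\geq2$ and any fixed $\xi$, expanding the square gives
\begin{equation}\label{eq:fixedfreq}
\E_{h\in G^{s-1}}\bigl|\widehat{\Delta_hf}(\xi)\bigr|^2=\E_{t\in G}\,e(\xi t)\|\Delta_tf\|_{U^{s-1}(G)}^{2^{s-1}}\leq\|f\|_{U^s(G)}^{2^s}.
\end{equation}

The \emph{dual function} of order $s$ of $f\colon G\to[-1,1]$ is
\[
\D_sf(n)\coloneqq\E_{h\in G^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f(n+\omega\cdot h).
\]
It is $1$-bounded, and we also view it as a periodic function on $\Z$. From the definition,
\begin{equation}\label{eq:dual}
\|f\|_{U^s(G)}^{2^s}=\E_{n\in G}f(n)\D_sf(n),\qquad\D_{s+1}f(n)=\E_{x\in G}f(x+n)\D_s(\Delta_xf)(n).
\end{equation}

\subsection{Classical estimates}\label{sub:classical}

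Davenport's theorem~\cite{davenport} states that, for $A>0$ and $N\geq3$,
\begin{equation}\label{eq:davenport}
\sup_{\alpha\in\R}\bigl|\E_{n\in[N]}\mu(n)e(\alpha n)\bigr|\ll_A(\log N)^{-A}.
\end{equation}
We also use the following elementary bounds, valid for $y\geq2$ (see~\cite[Chapters 1 and 2]{IK}):
\[
\sum_{y<p\leq2y}1\gg\frac y{\log y},\qquad\sum_{n\leq y}\frac{\tau(n)}n\ll(\log y)^2,\qquad\sum_{n\leq y}\tau(n)^2\ll y(\log y)^3.
\]

\section{Generalised von Neumann theorems}\label{sec:GVNT}

This section contains three standard applications of the Cauchy--Schwarz inequality. The first two are used for Theorem~\ref{thm:lower}, and the third connects that theorem to ergodic averages.

\subsection{Linear patterns}

\begin{lemma}\label{le:CS}
Let $m,R\in\N$, let $H$ be a finite abelian group, and let $\ell_1,\ldots,\ell_m\in H$. Put $z_i=(-\ell_i,1)\in H\times\Z$. If $F_1,\ldots,F_m\colon H\to\CC$ are $1$-bounded and $g\colon H\times\Z\to\CC$ is supported on $H\times[R]$, then
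\[
\Bigl|\E_{u\in[R]}\E_{x\in H}\,g(x,u)\prod_{i=1}^mF_i(x+u\ell_i)\Bigr|^{2^m}\ll_m\frac1{R^{m+1}}\sum_{u\in\Z,\,t\in\Z^m}\E_{x\in H}\Delta_{t_1z_1}\cdots\Delta_{t_mz_m}g(x,u).
\]
\end{lemma}

\begin{proof}
Call the average on the left $\Lambda$. Substitute $y=x+u\ell_m$, apply Cauchy--Schwarz in $y$ to remove $F_m(y)$, expand the square and undo the substitution. This gives $|\Lambda|^2\leq\frac1R\sum_{|t|<R}\Lambda_t$, where
\[
\Lambda_t=\E_{u\in[R]}\E_{x\in H}\,\Delta_{tz_m}g(x,u)\prod_{i<m}(\Delta_{t(\ell_i-\ell_m)}F_i)(x+u\ell_i).
\]
For $m=1$ this is the claim. For $m>1$, H\"older's inequality gives $|\Lambda|^{2^m}\ll_m\frac1R\sum_t|\Lambda_t|^{2^{m-1}}$, and we apply the case $m-1$ to each $\Lambda_t$.
\end{proof}

\begin{lemma}[Dilates of dual functions]\label{le:dual}
Let $s,N,V\in\N$, $d\in\Z$, $f\colon\Z/2N\Z\to[-1,1]$ and $\theta\colon\Z\to\CC$. Then
\[
\bigl|\E_{v\in[V]}\theta(v)\D_sf(dv)\bigr|\ll_s\|\theta\|_{U^s[V]}.
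\]
\end{lemma}

\begin{proof}
Let $H=(\Z/2N\Z)^s$, with standard generators $\mathbf e_1,\ldots,\mathbf e_s$. For $h\in H$, let $F_i(h)$ be the product of $f(\omega\cdot h)$ over those $\omega\in\{0,1\}^s$ whose first nonzero coordinate is the $i$th. Then
\[
\D_sf(dv)=\E_{h\in H}\prod_{i=1}^sF_i(h+vd\mathbf e_i).
\]
Apply Lemma~\ref{le:CS} with $m=s$, $R=V$, $\ell_i=d\mathbf e_i$ and $g(h,v)=\theta(v)1_{[V]}(v)$.
\end{proof}

\subsection{Polynomial patterns}

Let $T_1,\ldots,T_k$ be as in Theorem~\ref{thm:main}. For $a\in\Z^k$, write $T^af=f\circ T_1^{a_1}\cdots T_k^{a_k}$. The parameters $y$ in the next lemma are there only for the sake of the induction.

\begin{lemma}\label{le:PET}
Let $Q_1,\ldots,Q_m$ be polynomials in $n$ and $y=(y_1,\ldots,y_r)$, where $r\geq0$, with coefficients in $\Z^k$. There are $s\in\N$ and $C>0$, depending only on these polynomials, such that
\[
\Bigl\|\E_{n\in[N]}\theta(n)\prod_{i=1}^mT^{Q_i(n,y)}f_i\Bigr\|_{L^2(X)}\leq C\|\theta\|_{U^s[N]}
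\]
for all $N\in\N$, $y\in\Z^r$, $\theta\colon\Z\to\CC$ and all $1$-bounded measurable $f_1,\ldots,f_m$.
\end{lemma}

\begin{proof}
Degrees and leading coefficients are taken with respect to $n$, so that a leading coefficient is a nonzero polynomial in $y$. Let $d$ be an upper bound for the degrees, and let $w_j$ be the number of distinct leading coefficients among the $Q_i$ of degree $j$. We induct on $(w_d,\ldots,w_1)$ in the lexicographic well-ordering, allowing $m$ and $r$ to be arbitrary.

We may assume that $\theta$ is supported on $[N]$. A factor for which $Q_i$ does not involve $n$ can be taken out of the average and discarded. If no factor remains, the lemma holds with $s=1$. Otherwise, let $Q_1$ have the least degree $j\geq1$. By the invariance of $\nu$, the square of the left-hand side equals
\[
\frac1N\sum_{|h|<N}\int_X\E_{n\in[N]}\Delta_h\theta(n)\prod_i\bigl(T^{Q_i(n,y)-Q_1(n,y)}f_i\bigr)\bigl(T^{Q_i(n+h,y)-Q_1(n,y)}\overline{f_i}\bigr)\,d\nu.
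\]
Regard the exponents as one family of polynomials, with $h$ as an additional parameter. Replacing $n$ by $n+h$ does not change a leading term. Subtracting $Q_1$ leaves $w_d,\ldots,w_{j+1}$ unchanged and lowers $w_j$ by one. The induction hypothesis therefore applies, with $s$ and $C$ independent of $h$. By H\"older's inequality, the last display is at most
\[
\frac CN\sum_{|h|<N}\|\Delta_h\theta\|_{U^s[N]}\leq2C\Bigl(\frac1N\sum_{h\in\Z}\|\Delta_h\theta\|_{U^s[N]}^{2^s}\Bigr)^{1/2^s}=2C\|\theta\|_{U^{s+1}[N]}^2.\qedhere
\]
\end{proof}

\section{Quantitative uniformity of the M\"obius function}\label{sec:mobius}

We shall deduce Theorem~\ref{thm:lower} from the two propositions below, neither of which involves $\mu$. In this section implied constants may depend on the orders $r,s,m$. The letters $c,C$ denote positive constants that depend only on $s$ and may change from line to line.

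\begin{proposition}[A Gowers uniform divisor sum]\label{prop:I}
Let $r,W\geq2$ be integers, let $\mathcal P$ be the set of primes in $(W,2W]$, and put
\begin{equation}\label{eq:rho}
\rho(v)\coloneqq\E_{p\in\mathcal P}(1-p1_{p\mid v}),\qquad L\coloneqq(2W)^{2^{r+1}+1}.
\end{equation}
Then $\|\rho1_{(L,\infty)}\|_{U^r[V]}\ll W^{-1/2^r}\log W$ for every $V\in\N$.
\end{proposition}

\begin{proposition}[A Type II estimate for dual functions]\label{prop:II}
Let $s\geq2$ and $1\leq R\leq N$ be integers, and put $G=\Z/2N\Z$ and $V=\lfloor2N/R\rfloor$. For any $f\colon G\to[-1,1]$ and any $1$-bounded $b\colon\Z\to\CC$,
\begin{equation}\label{eq:II}
\E_{u\in[R]}\bigl|\E_{v\in[V]}b(v)\D_{s+1}f(uv)\bigr|^{2^s}\ll R^{-c}+R^C\|f\|_{U^s(G)}^{2^s}.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:I}}

We may assume that $V>L$. Let $\Omega\subset[-V,V]^{r+1}$ be the set of $(v,h)\in\Z\times\Z^r$ with $L<v+\omega\cdot h\leq V$ for all $\omega\in\{0,1\}^r$. The $2^r$th power of the norm is the average, over all tuples $(p_\omega)_{\omega\in\{0,1\}^r}$ of primes in $\mathcal P$, of
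\begin{equation}\label{eq:cubes}
\frac1{V^{r+1}}\sum_{(v,h)\in\Omega}\ \prod_{\omega\in\{0,1\}^r}(1-p_\omega1_{p_\omega\mid v+\omega\cdot h}).
\end{equation}
Fix a tuple and put $q=\prod_\omega p_\omega\leq(2W)^{2^r}$. The product in~\eqref{eq:cubes} has modulus at most $q$ and is $q$-periodic in each variable. Let $\sigma$ be its mean over $(\Z/q\Z)^{r+1}$. Tile $\Z^{r+1}$ by boxes of side $q$. If a point of $\Omega$ lies in a box not contained in $\Omega$, then some $v+\omega\cdot h$ is within $O(q)$ of $L$ or $V$. There are $O(qV^r)$ such points, so~\eqref{eq:cubes} is
\[
\ll|\sigma|+q^2/V\leq|\sigma|+1/W.
\]

By the Chinese remainder theorem, $\sigma$ is the product, over the distinct primes $p$ in the tuple, of
\[
\sigma_p=\E_{(v,h)\in(\Z/p\Z)^{r+1}}\prod_{\omega\colon p_\omega=p}(1-p1_{v+\omega\cdot h=0}).
\]
If $p$ occurs only once, then $\sigma_p=0$. If $p$ occurs $j\geq2$ times, then expanding the product gives $\sigma_p\ll p^{j-2}$, because any two of the forms $v+\omega\cdot h$ are linearly independent modulo $p$. Thus a tuple with exactly $i$ distinct primes has $\sigma\ll W^{2^r-2i}$. There are $O(W^i)$ such tuples, and $|\mathcal P|\gg W/\log W$. The average of $|\sigma|$ is therefore
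\[
\ll\Bigl(\frac{\log W}W\Bigr)^{2^r}\sum_{i\geq1}W^{2^r-i}\ll\frac{(\log W)^{2^r}}W,
\]
and the proposition follows.\qed

\subsection{A minor arc bound}

For an integer $V\geq2$, define $\psi(t)\coloneqq\max(0,1-V\|t\|)$ on $\R/\Z$. This is $V$ times the additive convolution of $1_{[-1/(2V),1/(2V)]}$ with itself. Hence
\begin{equation}\label{eq:fejer}
\psi(t)=\sum_{n\in\Z}\gamma_ne(nt)\qquad\text{with}\qquad\gamma_n\geq0,\quad\sum_{n\in\Z}\gamma_n=1.
\end{equation}
The following lemma is the heart of the proof.

\begin{lemma}\label{le:minor}
Let $m,R,N\in\N$, let $V\geq2$ be an integer, and put $G=\Z/2N\Z$ and $Q=2^mR^{2^m}$. Suppose that $\alpha\in\R/\Z$ satisfies
\begin{equation}\label{eq:minor}
\|q\alpha\|>Q/V\qquad\text{for all }q\in[Q].
\end{equation}
Let $\Phi_u(x)=\prod_{i=1}^mF_i(x+u\ell_i)$, where $\ell_i\in G$ and the $F_i\colon G\to\CC$ are $1$-bounded. Then
\[
\E_{u\in[R]}\sum_\xi\psi(u\xi-\alpha)\bigl|\widehat{\Phi_u}(\xi)\bigr|^2\ll R^{-1/2^m}.
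\]
\end{lemma}

\begin{proof}
For $u\in[R]$ put
\begin{equation}\label{eq:g}
g(x,u)\coloneqq\sum_\xi\psi(u\xi-\alpha)\widehat{\Phi_u}(\xi)e(\xi x)=\sum_{n\in\Z}\gamma_ne(-n\alpha)\Phi_u(x+nu),
\end{equation}
and put $g(x,u)=0$ for other $u$. By~\eqref{eq:fejer}, $g$ is $1$-bounded. By Parseval's identity, the quantity to be estimated is $\E_{u\in[R]}\E_{x\in G}\,g(x,u)\overline{\Phi_u(x)}$. In view of Lemma~\ref{le:CS}, it is enough to prove that
\begin{equation}\label{eq:diagonal}
\sum_{u\in\Z,\,t\in\Z^m}\E_{x\in G}\Delta_{t_1z_1}\cdots\Delta_{t_mz_m}g(x,u)\ll R^m.
\end{equation}

Suppose that the term indexed by $(u,t)$ is nonzero. Then $u_\omega\coloneqq u+\omega\cdot t$ lies in $[R]$ for every $\omega\in\{0,1\}^m$. The term is the mean of a product of translates of the functions $g(\cdot,u_\omega)$, conjugated when $|\omega|\coloneqq\omega_1+\cdots+\omega_m$ is odd. Inserting the Fourier expansion~\eqref{eq:g}, we find frequencies $\xi_\omega$ such that
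\[
\|u_\omega\xi_\omega-\alpha\|\leq\frac1V\quad\text{for all }\omega,\qquad\sum_\omega(-1)^{|\omega|}\xi_\omega=0\quad\text{in }\R/\Z.
\]
Define the integers $\Pi=\prod_\omega u_\omega$ and $q=\sum_\omega(-1)^{|\omega|}\Pi/u_\omega$. Multiplying the last relation by $\Pi$ shows that
\[
q\alpha=\sum_\omega(-1)^{|\omega|}\frac\Pi{u_\omega}(\alpha-u_\omega\xi_\omega)\quad\text{in }\R/\Z.
\]
Thus $|q|\leq Q$ and $\|q\alpha\|\leq Q/V$, so~\eqref{eq:minor} forces $q=0$. On the other hand,
\[
\frac q\Pi=\sum_\omega\frac{(-1)^{|\omega|}}{u+\omega\cdot t}=\int_0^1y^{u-1}\prod_{i=1}^m(1-y^{t_i})\,dy.
\]
If all the $t_i$ were nonzero, the integrand would have no zero in $(0,1)$, and the integral could not vanish. So some $t_i$ is zero. This leaves $O(R^m)$ nonzero terms in~\eqref{eq:diagonal}, each of modulus at most $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:II}}

Note that $V\geq2$ and $N\leq RV\leq2N$. We may assume that $b$ is supported on $[V]$.

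\textbf{Step 1: Passing to Fourier coefficients.} By the second identity in~\eqref{eq:dual}, H\"older's inequality and Lemma~\ref{le:dual}, for each $u$ we have
\[
\bigl|\E_{v\in[V]}b(v)\D_{s+1}f(uv)\bigr|^{2^s}\ll\E_{x\in G}\bigl\|v\mapsto b(v)f(x+uv)\bigr\|_{U^s[V]}^{2^s}.
\]
Let $\mathcal H=\Z^{s-1}\cap(-V,V)^{s-1}$, and put $\beta_h(t)=\E_{v\in[V]}\Delta_hb(v)e(vt)$ for $h\in\mathcal H$. By~\eqref{eq:Us} and Parseval's identity in $x$, the right-hand side is
\begin{equation}\label{eq:step1}
\ll\E_{h\in\mathcal H}\E_{x\in G}\bigl|\E_{v\in[V]}\Delta_hb(v)\,\Delta_{uh}f(x+uv)\bigr|^2=\E_{h\in\mathcal H}\sum_\xi|\beta_h(u\xi)|^2\bigl|\widehat{\Delta_{uh}f}(\xi)\bigr|^2.
\end{equation}

\textbf{Step 2: Localising the frequency.} Let $\alpha$ range over $\frac1V\Z/\Z$, and let $w_h(\alpha)\in[0,1]$ be the maximum of $|\beta_h(t)|^2$ on the arc $\|t-\alpha\|\leq1/V$. As in Gallagher's proof of the large sieve~\cite{gallagher}, this maximum is at most the integral of $V|\beta_h|^2+2|\beta_h\beta_h'|$ over the arc, by the fundamental theorem of calculus. Parseval's identity gives $\int_0^1|\beta_h|^2\leq1/V$ and $\int_0^1|\beta_h'|^2\ll V$. The arcs cover the circle twice, so Cauchy--Schwarz yields
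\begin{equation}\label{eq:sieve}
\sum_\alpha w_h(\alpha)\ll1.
\end{equation}
Since $\sum_\alpha\psi(t-\alpha)=1$ for all $t$, we have $|\beta_h(t)|^2\leq\sum_\alpha w_h(\alpha)\psi(t-\alpha)$. Averaging~\eqref{eq:step1} over $u$, we see that the left-hand side of~\eqref{eq:II} is
\begin{equation}\label{eq:step2}
\ll\E_{h\in\mathcal H}\sum_\alpha w_h(\alpha)\,\E_{u\in[R]}\sum_\xi\psi(u\xi-\alpha)\bigl|\widehat{\Delta_{uh}f}(\xi)\bigr|^2.
\end{equation}

\textbf{Step 3: The minor arcs.} Put $m=2^{s-1}$ and $Q=2^mR^{2^m}$. Call $\alpha$ \emph{minor} if it satisfies~\eqref{eq:minor}, and \emph{major} otherwise. For fixed $h$, the function
\[
\Delta_{uh}f(x)=\prod_{\omega\in\{0,1\}^{s-1}}f\bigl(x+u(\omega\cdot h)\bigr)
\]
has the form $\Phi_u(x)$ of Lemma~\ref{le:minor}. By that lemma and~\eqref{eq:sieve}, the minor $\alpha$ contribute $O(R^{-1/2^m})$ to~\eqref{eq:step2}.

\textbf{Step 4: The major arcs.} If $\alpha=j/V$ is major, then $qj\equiv i\pmod V$ for some $q\in[Q]$ and some integer $|i|\leq Q$. Each such congruence has at most $q$ solutions, so there are $O(Q^3)$ major $\alpha$.

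Fix one of them, and fix $u\in[R]$. The condition $\psi(u\xi-\alpha)\neq0$ allows $O(N/V)=O(R)$ values of $u\xi$, and hence $O(R^2)$ values of $\xi$. These values do not depend on $h$. Since $|uh_i|<2N$ for $h\in\mathcal H$, the map $h\mapsto uh$ from $\mathcal H$ to $G^{s-1}$ is at most $2^{s-1}$-to-one. For each $\xi$ we therefore get from~\eqref{eq:fixedfreq} that
\[
\E_{h\in\mathcal H}\bigl|\widehat{\Delta_{uh}f}(\xi)\bigr|^2\ll R^{s-1}\E_{h\in G^{s-1}}\bigl|\widehat{\Delta_hf}(\xi)\bigr|^2\leq R^{s-1}\|f\|_{U^s(G)}^{2^s}.
\]
Bounding $w_h$ and $\psi$ by $1$, we conclude that the major $\alpha$ contribute $O(Q^3R^{s+1}\|f\|_{U^s(G)}^{2^s})$ to~\eqref{eq:step2}. This proves~\eqref{eq:II}.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $f$ be $\mu1_{[N]}$ regarded as a function on $G=\Z/2N\Z$. Put $D=\D_{s+1}f$ and $\eta=\|\mu\|_{U^s[N]}$. By~\eqref{eq:cyclic} and~\eqref{eq:dual}, we have $\|f\|_{U^s(G)}\leq\eta$ and
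\begin{equation}\label{eq:correlation}
\|\mu\|_{U^{s+1}[N]}^{2^{s+1}}=\frac{2^{s+1}}N\sum_{n\leq N}\mu(n)D(n).
\end{equation}
Let $W\geq2$ be an integer, and define $\rho$ and $L$ by~\eqref{eq:rho} with $r=s+1$. We assume that $2WL\leq N$ and choose $W$ at the end.

\textbf{Step 1: Decomposing $\mu$.} On $\N$ we have $\rho=1*\kappa$ with $\kappa=\delta_1-\E_{p\in\mathcal P}\,p\delta_p$, so $\mu*\rho=\kappa$. Put
\[
\mu_W=\mu1_{[W]},\qquad\rho_0=\rho1_{[L]},\qquad\rho_1=\rho1_{(L,\infty)},\qquad a=\mu_W*\rho_0-\delta_1.
\]
Convolving the identity $\mu*(\rho_0+\rho_1)=\kappa$ with $\mu_W$ gives
\begin{equation}\label{eq:vaughan}
\mu=\mu_W*\kappa-(\mu*\mu_W)*\rho_1-a*\mu.
\end{equation}
Since $\rho_0=1$ and $\mu_W=\mu$ on $[W]$, the function $a$ vanishes on $[W]$. It is thus supported on $(W,WL]$. An integer in $[L]$ has $O(1)$ prime factors in $\mathcal P$, so $\rho_0\ll\log W$ and $a(u)\ll\tau(u)\log N$.

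We insert~\eqref{eq:vaughan} into $\sum_{n\leq N}\mu(n)D(n)$. The first term contributes at most $W(1+2W)\ll N/W$ in modulus.

\textbf{Step 2: The Type I sum.} By Lemma~\ref{le:dual} and Proposition~\ref{prop:I} with $V=\lfloor N/d\rfloor$, the second term contributes at most
\[
\sum_{d\leq N}\tau(d)\Bigl|\sum_{v\leq N/d}\rho_1(v)D(dv)\Bigr|\ll\sum_{d\leq N}\tau(d)\frac NdW^{-c}\log W\ll NW^{-c}(\log N)^3.
\]

\textbf{Step 3: The Type II sum.} The third term contributes at most $\sum_R\Sigma_R$, where $R$ runs over the powers of $2$ in $(W,2WL)$ and
\[
\Sigma_R=\sum_{R/2<u\leq R}|a(u)|\,\Bigl|\sum_{v\leq N/u}\mu(v)D(uv)\Bigr|.
\]
Let $V=\lfloor2N/R\rfloor$, so that every $v$ here lies in $[V]$. We separate the variables by writing $1_{v\leq N/u}=\int_0^1e(vt)\sum_{1\leq j\leq N/u}e(-jt)\,dt$. The sum over $j$ is bounded by $\min(V,1/\|t\|)$, which has integral $O(\log N)$. Hence
\[
\Sigma_R\ll N(\log N)\sup_{t\in\R}\,\E_{u\in[R]}|a(u)|\,\bigl|\E_{v\in[V]}\mu(v)e(vt)D(uv)\bigr|.
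\]
We have $\E_{u\in[R]}|a(u)|^2\ll(\log N)^5$. The Cauchy--Schwarz and H\"older inequalities and Proposition~\ref{prop:II} now give
\[
\Sigma_R\ll N(\log N)^4(R^{-c}+R^C\eta).
\]
There are $O(\log N)$ values of $R$, and all of them satisfy $W<R\leq W^C$.

\textbf{Step 4: Choosing $W$.} Collecting these bounds in~\eqref{eq:correlation}, we obtain
\begin{equation}\label{eq:recursion}
\|\mu\|_{U^{s+1}[N]}^{2^{s+1}}\ll(\log N)^5(W^{-c}+W^C\eta).
\end{equation}
The term $h=0$ in the second expression in~\eqref{eq:Us} shows that $\eta\geq N^{-(s+1)/2^s}\geq1/N$. Take $W=\lfloor\eta^{-\varepsilon}\rfloor$, where $\varepsilon>0$ is small in terms of $s$. If $W<2$, then $\eta\gg1$ and~\eqref{eq:lower} is trivial. Otherwise $2\leq W\leq N^\varepsilon$, so the assumption $2WL\leq N$ holds. The right-hand side of~\eqref{eq:recursion} is then $\ll(\log N)^5(\eta^{c\varepsilon}+\eta^{1/2})$. As $2^{s+1}>5$, this proves~\eqref{eq:lower}.

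It remains to deduce~\eqref{eq:uniform}. The case $s=1$ is contained in~\eqref{eq:davenport}. The case $s=2$ also follows from~\eqref{eq:davenport}, because Parseval's identity gives
\[
\|\mu\|_{U^2[N]}^4=N\int_0^1\bigl|\E_{n\in[N]}\mu(n)e(\alpha n)\bigr|^4\,d\alpha\leq\sup_{\alpha\in\R}\bigl|\E_{n\in[N]}\mu(n)e(\alpha n)\bigr|^2.
\]
The remaining cases follow from~\eqref{eq:lower} by induction on $s$.\qed

\section{Proof of the pointwise ergodic theorem}\label{sec:main}

\subsection{A lacunary subsequence argument}

\begin{lemma}\label{le:lacunary}
Let $1<r<\infty$, and let $g_1,g_2,\ldots$ be functions on $X$ with $\|g_n\|_{L^r(X)}\leq1$. Suppose that the averages $S_N=\E_{n\in[N]}g_n$ satisfy
\begin{equation}\label{eq:L1}
\|S_N\|_{L^1(X)}\ll_B(\log N)^{-B}\qquad\text{for all }B>0,\ N\geq3.
\end{equation}
Then $(\log N)^AS_N\to0$ almost everywhere, for every $A\geq0$.
\end{lemma}

\begin{proof}
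Choose $\varepsilon\in(0,1)$ with $r(1-\varepsilon(A+1))>1$, and put $N_j=\lceil\exp(j^\varepsilon)\rceil$ for $j\in\N$. Implied constants may depend on $A$, $r$ and $\varepsilon$. For $N_j\leq N<N_{j+1}$ we have $(\log N)^A|S_N|\ll Y_j+Z_j$, where
\[
Y_j=j^{\varepsilon A}|S_{N_j}|,\qquad Z_j=\frac{j^{\varepsilon A}}{N_j}\sum_{N_j<n\leq N_{j+1}}|g_n|.
\]
Taking $B=A+2/\varepsilon$ in~\eqref{eq:L1} gives $\|Y_j\|_{L^1(X)}\ll j^{-2}$. Since $N_{j+1}-N_j\ll j^{\varepsilon-1}N_j$, the triangle inequality gives $\|Z_j\|_{L^r(X)}\ll j^{\varepsilon(A+1)-1}$. By the choice of $\varepsilon$, the function $\sum_j(Y_j+Z_j^r)$ is integrable. Hence $Y_j$ and $Z_j$ tend to $0$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Replacing each infinite $q_i$ by a large finite exponent, we may assume that $\sum_i1/q_i=1/r$ with $1<r<\infty$. We may also assume that $\|f_i\|_{L^{q_i}(X)}\leq1$ for all $i$. Put
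\[
g_n(x)=\mu(n)\prod_{i=1}^kf_i(T_i^{P_i(n)}x).
\]
H\"older's inequality gives $\|g_n\|_{L^r(X)}\leq1$, so by Lemma~\ref{le:lacunary} it suffices to verify~\eqref{eq:L1}.

Let $K\geq1$. Replacing every $f_i$ by $f_i1_{|f_i|\leq K}$ turns $g_n$ into $g_n1_{X\setminus E_n}$, where $\nu(E_n)\leq k/K$ by Markov's inequality. By H\"older's inequality, $\|g_n1_{E_n}\|_{L^1(X)}\leq(k/K)^{1-1/r}$. We apply Lemma~\ref{le:PET} to the truncated functions divided by $K$, taking $\theta=\mu$ and letting $Q_i$ be $P_i$ times the $i$th standard basis vector of $\Z^k$. This gives
\[
\|S_N\|_{L^1(X)}\ll_{P_1,\ldots,P_k}K^k\|\mu\|_{U^s[N]}+K^{-(1-1/r)},
\]
where $s$ depends only on $P_1,\ldots,P_k$. Given $B>0$, take $K=(\log N)^{Br/(r-1)}$. The second term is then $(\log N)^{-B}$. The first is $O((\log N)^{-B})$ by~\eqref{eq:uniform}, which was proved in Section~\ref{sec:mobius}. This establishes~\eqref{eq:L1} and completes the proof.\qed

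\end{document}
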